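\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate,mathtools}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}

\title[Stability and finiteness of universal covers]{Stability and finiteness of universal covers under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

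\begin{document}

\begin{abstract}
Let $X_i$ be simply connected $n$-dimensional Alexandrov spaces of curvature at least $-1$, with discrete groups of isometries $\Gamma_i$ such that $\diam(X_i/\Gamma_i)\le D$. We prove that if
\[
(X_i,p_i)\xrightarrow{GH}(X,p)
\]
without collapse, then $X_i$ is homeomorphic to $X$ for all large $i$. The spaces may be non-compact, and the quotients may collapse.

It follows that closed $n$-manifolds with $\sec\ge-1$, diameter at most $D$ and non-collapsed universal cover have only finitely many universal covers up to homeomorphism. For aspherical manifolds no volume assumption is needed.

The main step uses no curvature bound and applies to all Ricci limit spaces. We deform the limit group, together with its action on $X$, in a finite-dimensional family of Lie groups which contains the groups $\Gamma_i$, modulo finite normal subgroups, as lattices.
\end{abstract}
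\maketitle
\tableofcontents

\section{Introduction}

Let $M_i$ be closed Riemannian $n$-manifolds with a lower curvature bound and $\diam(M_i)\le D$. A standard way to study such a sequence is to pass to the universal covers $X_i$, with deck groups $\Gamma_i$, and to take an equivariant Gromov--Hausdorff limit
\[
(X_i,p_i,\Gamma_i)\xrightarrow{eGH}(X,p,G).
\]
The basic problem is to decide how much of the topology of $X_i$ can be read off from $X$. If $X$ is compact and there is no collapse, Perelman's stability theorem gives a complete answer.

\begin{theorem}[\cite{Per,Kap}]\label{thm:perelman}
If compact $n$-dimensional Alexandrov spaces $X_i$ of curvature $\ge-1$ converge to a compact $n$-dimensional space $X$, then $X_i$ is homeomorphic to $X$ for all large $i$.
\end{theorem}

This yields the homeomorphism finiteness of closed manifolds with $\sec\ge-1$, $\diam\le D$ and $\vol\ge v$; see also \cite{GPW}. Universal covers, however, are usually not compact, and pointed convergence sees only bounded sets. Large round spheres converge to $\R^n$, and suitable Berger spheres converge to $\R^2\times S^1$.

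Zamora \cite{Z20} proposed that discrete cocompact actions should prevent topology from escaping to infinity, at least at the level of the fundamental group. He conjectured that $X$ is simply connected, and proved this when $\diam(X_i/\Gamma_i)\to0$. The case $\mathrm{Ric}\ge0$ is due to Pan and Rong \cite{PR}. For a general diameter bound, Wang proved the following.

\begin{theorem}[\cite{W23}]\label{thm:wang}
Let $X_i$ be simply connected proper geodesic spaces, and let $\Gamma_i\subset\Iso(X_i)$ be discrete with $\diam(X_i/\Gamma_i)\le D$. Suppose that $(X_i,p_i,\Gamma_i)$ converges to $(X,p,G)$, where $X$ is semi-locally simply connected and $G$ is a Lie group. Then the identity component $G_0$ is nilpotent, and the quotient of $X$ by the maximal torus of $G_0$ is simply connected.
\end{theorem}

Behind these results lies a stronger question: does $X$ determine the entire topology of $X_i$? For tori with $\sec\ge-1$ the answer is yes, as Bru\`e, Naber and Semola \cite{BNS} showed that $X$ is homeomorphic to $\R^n$. They apply Theorem~\ref{thm:perelman} to non-collapsed finite covers of bounded diameter. Such covers do not exist in general. They would confine the groups $\Gamma_i$ to finitely many commensurability classes, which already fails for nilmanifolds. Limits of nilmanifolds are treated by Rong \cite{Rong}. For collapse with non-collapsed covers under stronger regularity assumptions, see \cite{CR,W26}.

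We answer the question for all non-collapsing sequences, with no assumption on the groups.

\begin{mainthm}
Let $(X_i,p_i)$ be complete, simply connected $n$-dimensional Alexandrov spaces of curvature $\ge-1$. Suppose that there are discrete subgroups $\Gamma_i\subset\Iso(X_i)$ with $\diam(X_i/\Gamma_i)\le D$, and that
\[
(X_i,p_i)\xrightarrow{GH}(X,p),\qquad \dim X=n.
\]
Then $X_i$ is homeomorphic to $X$ for all sufficiently large $i$. The homeomorphisms can be chosen to be pointed $\ep_i$-Gromov--Hausdorff approximations with $\ep_i\to0$.
\end{mainthm}

The first consequence is a finiteness theorem in which the volume of $M$ may be arbitrarily small and $\pi_1(M)$ is unrestricted.

\begin{corollary}\label{cor:finite}
Given $n$ and $D,v>0$, there are only finitely many homeomorphism types among the universal covers $\widetilde M$ of closed Riemannian $n$-manifolds $M$ with
\[
\sec_M\ge-1,\qquad \diam(M)\le D,\qquad \vol B_1(\tilde p)\ge v\ \text{ for some }\tilde p\in\widetilde M.
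\]
In particular, up to isomorphism there are only finitely many possibilities for the sequence of groups $(\pi_q(M))_{q\ge2}$, whether or not these are finitely generated.
\end{corollary}

The universal cover of an aspherical manifold need not be Euclidean \cite{Davis}. For these manifolds the volume assumption can be dropped.

\begin{corollary}\label{cor:aspherical}
Given $n$ and $D>0$, closed aspherical Riemannian $n$-manifolds with $\sec\ge-1$ and $\diam\le D$ have only finitely many universal covers up to homeomorphism.
\end{corollary}

\begin{example}\label{ex:sharp}
Round spheres of radius $i$, with their full or their trivial isometry groups, show that the Main Theorem needs both discreteness and the diameter bound. The tori $\R^n/i\Z^n$ with the groups $\Z^n/i\Z^n$ show that it needs simple connectivity. The Aloff--Wallach spaces show that Corollary~\ref{cor:finite} needs the volume bound.

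Next, let $X_i$ be the Heisenberg group with a left-invariant metric scaled up by the factor $i$, and let $\Gamma_i$ be a lattice with $\diam(X_i/\Gamma_i)\to0$. Then $X=G=\R^3$. The space $X_i$ is not quasi-isometric to $X$, and no finite index subgroup of $\Gamma_i$ embeds in $G$. So the homeomorphisms in the Main Theorem cannot be controlled globally by the metric of $X$ or by the action of $G$.
\end{example}

This example suggests deforming the limit. Our central structural result says that this is always possible. It assumes neither a curvature bound nor non-collapsing. In particular it applies under $\mathrm{Ric}\ge-(n-1)$ and to $\mathrm{RCD}(K,N)$ spaces, where the limit group is known to be a Lie group.

\begin{theorem}\label{thm:deform}
Let $X_i$ be simply connected proper geodesic spaces, and let $\Gamma_i\subset\Iso(X_i)$ be discrete with $\diam(X_i/\Gamma_i)\le D$. Suppose that
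\[
(X_i,p_i,\Gamma_i)\xrightarrow{eGH}(X,p,G),
\]
where $X$ is proper and $G$ is a Lie group. After passing to a subsequence, there are a compact contractible semialgebraic set $V$, points $t_i\to t_\infty$ in $V$, and for each $t\in V$ a Lie group structure $G^t$ on the manifold $G$ and an action of $G^t$ on $X$ by homeomorphisms, such that:
\begin{enumerate}
\item the group operations and the actions are jointly continuous in $t$ and their arguments, and for $t=t_\infty$ they are the given ones;
\item each $G^t$ acts properly and has the same orbits as $G$;
\item there are homomorphisms $\theta_i\colon\Gamma_i\to G^{t_i}$, with finite kernel and discrete cocompact image, such that along any subsequence
\[
\gamma_i\to g\quad\Longleftrightarrow\quad\theta_i(\gamma_i)\to g.
\]
\end{enumerate}
\end{theorem}

Thus each $\Gamma_i$ acts properly and cocompactly on the limit space itself. We denote this action by $\rho_i$. It allows us to turn a stability theorem for balls into a global one.

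\begin{theorem}\label{thm:glue}
In the setting of Theorem~\ref{thm:deform}, let $X$ be a topological manifold or a finite-dimensional Alexandrov space. Suppose that for every $R$ the Gromov--Hausdorff approximations $h_i\colon B_R(p_i)\to X$ are open embeddings for large $i$. Then, along a subsequence, there are homeomorphisms $f_i\colon X_i\to X$ such that $f_i(z_i)\to x$ whenever $z_i\to x$, and
\[
\sup_{\gamma\in\Gamma_i,\ z\in X_i}d\big(f_i^{-1}\rho_i(\gamma)f_i(z),\,\gamma z\big)\longrightarrow0 .
\]
\end{theorem}

The hypothesis on $h_i$ also holds when $X_i$ and $X$ are Riemannian $n$-manifolds and $\mathrm{Ric}_{X_i}\ge-(n-1)$, by Cheeger--Colding \cite[Appendix~1]{CC}; see \cite[Section~3]{KM} for the pointed form. So $X_i$ is homeomorphic to $X$ in that case as well.

Finally, we describe the collapsing manifolds themselves up to homotopy.

\begin{theorem}\label{thm:quotient}
Let $M_i$ be closed Riemannian $n$-manifolds with $\sec\ge-1$ and $\diam\le D$ whose universal covers converge to an $n$-dimensional space $X$. After passing to a subsequence, $\theta_i$ embeds $\pi_1(M_i)$ as a lattice in $G^{t_i}$, this lattice acts freely on $X$, and $M_i$ is homotopy equivalent to the closed topological manifold $X/\theta_i(\pi_1(M_i))$.
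\end{theorem}

We do not know whether these two manifolds must be homeomorphic.

The paper is organized as follows. Section~2 collects the results that we quote. Section~3 identifies $\Gamma_i$, near the identity, with a lattice in a nilpotent Lie group. This local picture is due to Breuillard--Green--Tao \cite{BGT} and Zamora \cite{Z20}. Wang \cite{W26} has used it to build nilpotent models for local covers that are close to cones.

Section~4 constructs the groups $G^t$, and contains the main difficulty. The group $G/G_0$ is finitely presented, but the identities among its relators need not be finitely generated. Each identity gives a condition which holds for large $i$, and we need all of them for a single $i$. We show that these conditions are polynomial equations in finitely many parameters, and apply Hilbert's basis theorem, as one does for representation varieties.

Section~5 deforms the action on $X$ and completes the proof of Theorem~\ref{thm:deform}. It uses a global slice, as in \cite{Abels}, and the averaging argument by which the cohomology of a proper groupoid vanishes \cite{Crainic}. Section~6 proves Theorem~\ref{thm:glue} by adapting Perelman's gluing procedure to infinitely many charts, and deduces the Main Theorem and its corollaries. Section~7 proves Theorem~\ref{thm:quotient}.

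\section{Preliminaries}

Until the end of Section~5 we work under the hypotheses of Theorem~\ref{thm:deform}.

\subsection{Equivariant convergence}
We refer to \cite{FY92} for the definition, and fix approximations realizing the convergence. A bounded sequence $z_i\in X_i$ converges to $x\in X$ if its images under the approximations do. We write $\gamma_i\to g$ if $\gamma_iz_i\to gx$ whenever $z_i\to x$. Put
\[
\Gamma_i(R)=\{\gamma\in\Gamma_i: d(\gamma p_i,p_i)\le R\},
\]
a finite set, and define the compact set $G(R)$ in the same way. A sequence $\gamma_i$ is \emph{bounded} if it lies in $\Gamma_i(R)$ for some $R$.

It is convenient to fix a non-principal ultrafilter on $\mathbb N$. In Sections~2--6, limits and the symbols $O(\cdot)$, $o(\cdot)$ refer to this ultrafilter. Assertions involving $i$ are meant for \emph{almost all} $i$, that is, on a set in the ultrafilter, and sequences that agree for almost all $i$ are identified. Taking limits is then a surjective homomorphism from the group of bounded sequences onto $G$.

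We often use the following principle. If a property holds for every sequence of choices, then for almost all $i$ it holds for all choices. Indeed, one could otherwise choose a counterexample for each $i$.

\subsection{Presentations}
The simple connectivity of $X_i$ enters Theorem~\ref{thm:deform} only through the next lemma.

\begin{lemma}\label{lem:present}
Put $\Sigma_i=\Gamma_i(20D)$.
\begin{enumerate}
\item Each element of $\Gamma_i(R)$ is a product of at most $R/D+1$ elements of $\Sigma_i$.
\item A map $\theta$ from $\Sigma_i$ to a group which satisfies $\theta(ab)=\theta(a)\theta(b)$ whenever $a,b,ab\in\Sigma_i$ extends to a homomorphism on $\Gamma_i$.
\item The group $Q=G/G_0$ is finitely presented.
\end{enumerate}
\end{lemma}

Part (1) follows by subdividing a geodesic. Part (2) goes back to Macbeath \cite{Mac}; see \cite[Lemma~2.9]{W23}. Part (3) is \cite[Theorem~1.6]{W23}, applied to $G_0$.

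\subsection{Nilpotent Lie groups}
A nilpotent Lie bracket on a finite-dimensional real vector space makes it a simply connected Lie group under the Baker--Campbell--Hausdorff product $*$. The $m$-th power of $x$ is $mx$, and continuous endomorphisms are linear. By Malcev's theorem, an endomorphism of a lattice extends uniquely to the whole group \cite[Chapter~II]{Rag}.

Call a bracket on $\R^j$ \emph{triangular} if $[e_b,e_a]\in\mathrm{span}\{e_c:c<a\}$ for all $a<b$. In this case
\[
(s_1,\dots,s_j)\longmapsto s_1e_1*\dots*s_je_j
\]
is a bijection of $\R^j$ tangent to the identity at $0$. This map and its inverse are polynomial in the variables and in the structure constants.

\subsection{The escape norm}
Let $\g$ be the Lie algebra of $G$. Give it a Euclidean norm whose unit ball is sufficiently small; in particular, $\exp$ is injective on the ball of radius $3$. Choose finite symmetric sets $A_i\subset\Gamma_i$ such that:
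\begin{itemize}
\item if $\gamma_i\to\exp x$ with $|x|<1$, then $\gamma_i\in A_i$;
\item every sequence $\gamma_i\in A_i$ converges to some $\exp x$ with $|x|\le1$.
\end{itemize}
The \emph{escape norm} of $\gamma\in\Gamma_i$ is $\|\gamma\|=1/m$, where $m$ is the least positive integer with $\gamma^m\notin A_i$. If there is no such $m$, then $\|\gamma\|=0$. Looking at powers, we see that for $0<\eta\le1/2$,
\begin{equation}\label{eq:norm}
\begin{aligned}
\|\gamma_i\|\le\eta&\ \Longrightarrow\ \gamma_i\to\exp x\text{ with }|x|\le2\eta,\\
\gamma_i\to\exp x\text{ with }|x|<\eta&\ \Longrightarrow\ \|\gamma_i\|<\eta .
\end{aligned}
\end{equation}
Any such sets $A_i$ are strong approximate groups with a uniform constant \cite[Section~7]{BGT}. Hence \cite[Theorem~8.1]{BGT} gives the following; see also \cite[Section~2]{Z26}.

\begin{theorem}[\cite{BGT}]\label{thm:BGT}
There is a constant $C$ such that, for any elements of $\Gamma_i$ and any $a\in A_i$,
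\[
\|\gamma_1\cdots\gamma_m\|\le C\sum_k\|\gamma_k\|,\qquad
\|a\gamma a^{-1}\|\le C\|\gamma\|,\qquad
\|[\gamma,\delta]\|\le C\|\gamma\|\,\|\delta\|.
\]
\end{theorem}

Thus $H_i=\{\gamma:\|\gamma\|=0\}$ is a finite subgroup, and it converges to $\{e\}$ by \eqref{eq:norm}. Any sequence of subgroups converging to $\{e\}$ lies in $A_i$, and hence in $H_i$. So $\Sigma_i$ normalizes $H_i$, and $H_i$ is normal. After replacing $A_i$ by $A_iH_i$, the escape norm descends to $\Gamma_i/H_i$, where it vanishes only at $e$. Convergence of sequences and Lemma~\ref{lem:present} also descend to $\Gamma_i/H_i$, since $H_i\to\{e\}$ and $H_i\subset\Sigma_i$.

\subsection{Alexandrov spaces}
The isometry group of a finite-dimensional Alexandrov space is a Lie group \cite{FY94}. We also need the following two theorems.

\begin{theorem}[\cite{Per}, {\cite[Section~7]{Kap}}]\label{thm:pointed}
Let $(X_i,p_i)$ be complete $n$-dimensional Alexandrov spaces of curvature $\ge-1$ converging to an $n$-dimensional space $(X,p)$. Then the convergence is realized by approximations $h_i\colon B_{R_i}(p_i)\to X$, with $R_i\to\infty$, which are open embeddings.
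\end{theorem}

\begin{theorem}[\cite{EK,Sieb}; see {\cite[Section~4]{Kap}}]\label{thm:sieb}
Let $X$ be a metric space which is a topological manifold or a finite-dimensional Alexandrov space, and let $U^1\Subset U^2\Subset U^3\Subset X$ be open sets. For every $\eta>0$ there is $\eta'>0$ with the following property. If an open embedding $\varphi\colon U^3\to X$ is $\eta'$-close to the inclusion, then there is an open embedding $\psi\colon U^3\to X$, $\eta$-close to the inclusion, which is the identity on $U^1$ and equals $\varphi$ outside $U^2$.
\end{theorem}

\section{Discrete groups near the identity}

In this section and the next we replace $\Gamma_i$ by $\Gamma_i/H_i$. The following theorem is a form of the nilprogression theorem of \cite{BGT,Z20}. We derive it directly from Theorem~\ref{thm:BGT}, because we need the precise lifting statements (2) and (3).

\begin{theorem}\label{thm:local}
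There are nilpotent brackets on $\g$ converging to its given bracket, lattices $\Delta_i$ in the corresponding groups $N_i=(\g,*_i)$, and homomorphisms $\pi_i\colon\Delta_i\to\Gamma_i$, such that:
\begin{enumerate}
\item $\Delta_i$ is generated by $\dim G$ elements tending to $0$, and $\pi_i(\lambda_i)\to\exp x$ whenever $\lambda_i\to x$;
\item if $x\in\g$ and $\gamma_i\to\exp x$, there is a unique sequence $\lambda_i\in\Delta_i$ with $\lambda_i\to x$ and $\pi_i(\lambda_i)=\gamma_i$;
\item if $\gamma_i\to g\in G$, there are automorphisms $\alpha_i$ of $N_i$ with $\alpha_i(\Delta_i)=\Delta_i$, $\alpha_i\to\Ad g$ and $\pi_i(\alpha_i\lambda)=\gamma_i\pi_i(\lambda)\gamma_i^{-1}$ for all $\lambda\in\Delta_i$.
\end{enumerate}
\end{theorem}

For the rest of the section we suppress the index $i$. A \emph{scale} is a sequence $\ep$ of positive numbers tending to $0$. Let $\Gamma[\ep]$ be the group of sequences $\gamma$ with $\|\gamma\|=O(\ep)$.

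\begin{lemma}\label{lem:velocity}
There is a homomorphism $L_\ep\colon\Gamma[\ep]\to(\g,+)$ such that $\gamma^m\to\exp(sL_\ep\gamma)$ for every sequence of integers $m$ with $m\ep\to s\in\R$. It satisfies $|L_\ep\gamma|=\lim\|\gamma\|/\ep$. A sequence $\delta\to g$ normalizes $\Gamma[\ep]$, and $L_\ep(\delta\gamma\delta^{-1})=\Ad g\,(L_\ep\gamma)$.
\end{lemma}

\begin{proof}
We have $\|\gamma^m\|=O(|m|\ep)$. By \eqref{eq:norm}, $\lim\gamma^m$ therefore exists and depends only on $s$, and it is a continuous one-parameter subgroup. This defines $L_\ep\gamma$. This subgroup leaves the exponential image of the unit ball at time $1/|L_\ep\gamma|$, which gives the formula for $|L_\ep\gamma|$. The powers $(\delta\gamma\delta^{-1})^m$ converge to $\exp(s\Ad g\,(L_\ep\gamma))$. In particular they lie in $A$ when $m\ep\to0$, and the last assertion follows.

For additivity, let $\gamma,\delta\in\Gamma[\ep]$ and $m=\lfloor s/\ep\rfloor$, with $s>0$ small. Put $c_k=\delta^{-1}\gamma^{-k}\delta\gamma^k$. Then
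\[
(\gamma\delta)^m=\gamma^m(\delta c_{m-1})\cdots(\delta c_0)=\gamma^m\delta^m\zeta,
\]
where $\zeta$ is a product of $m$ conjugates of the $c_k$ by powers of $\delta$ lying in $A$. Theorem~\ref{thm:BGT} gives $\|c_k\|=O(s\ep)$ and $\|\zeta\|=O(s^2)$, with constants independent of $s$. In the limit,
\[
\exp(sL_\ep(\gamma\delta))=\exp(sL_\ep\gamma)\exp(sL_\ep\delta)\exp(O(s^2)).
\]
Now differentiate at $s=0$.
\end{proof}

\begin{definition}
A \emph{model of rank $j$} consists of:
\begin{itemize}
\item scales $\ep_1\le\dots\le\ep_j$ and a bounded sequence of triangular brackets on $\R^j$ for which, with $x_a=\ep_ae_a$, the set $\Delta=\{n_1x_1*\dots*n_jx_j:n_a\in\Z\}$ is a subgroup;
\item a homomorphism $\pi\colon\Delta\to\Gamma$ such that $u_a=\pi(x_a)\in\Gamma[\ep_a]$ and the vectors $v_a=L_{\ep_a}u_a$ are linearly independent.
\end{itemize}
Let $W$ be the group of sequences $\pi(\lambda)$ with $\lambda\to0$. The model is \emph{complete} if $j=0$ or $\Gamma[\ep_j]\subset W$.
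\end{definition}

Given a model, let $\iota\colon\R^j\to\g$ be the linear injection with $\iota(e_a)=v_a$. The lattices $\Delta$ become dense in $\R^j$. By Lemma~\ref{lem:velocity}, $\lambda\to x$ implies $\pi(\lambda)\to\pi_\infty(x)$, where, for the limit bracket,
\[
\pi_\infty(s_1e_1*\dots*s_je_j)=\exp(s_1v_1)\cdots\exp(s_jv_j).
\]
So $\pi_\infty$ is a homomorphism of Lie groups with differential $\iota$. If $\lambda=O(\ep)$ for a scale $\ep$, then its exponents satisfy $n_a\ep_a=O(\ep)$, and Lemma~\ref{lem:velocity} gives
\begin{equation}\label{eq:linear}
\pi(\lambda)\in\Gamma[\ep],\qquad L_\ep\pi(\lambda)=\sum_a\lim\frac{n_a\ep_a}{\ep}\,v_a=\iota\Big(\lim\frac\lambda\ep\Big).
\end{equation}
Taking $\ep=|\lambda|$ shows that $\|\pi(\lambda)\|$ is comparable to $|\lambda|$ whenever $\lambda\to0$. In particular, $\pi$ is injective on sequences tending to $0$.

\begin{lemma}\label{lem:subst}
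Let $\gamma$ be bounded, and suppose that $\gamma u_a\gamma^{-1}=\pi(x_a')$ with $x_a'\to0$ for each $a$. Then $x_a'=O(\ep_a)$, and $x_a\mapsto x_a'$ extends to an endomorphism of $\Delta$.
\end{lemma}

\begin{proof}
The estimate holds because $\gamma u_a\gamma^{-1}\in\Gamma[\ep_a]$. The group $\Delta$ is presented by the relations which write $x_b^{\pm1}x_ax_b^{\mp1}$, for $a<b$, as ordered products. Each relator is a product of boundedly many powers $x_c^n$ with $n\ep_c\to0$. Substituting $x_c'$ for $x_c$ therefore gives a sequence which tends to $0$ and lies in $\ker\pi$. Such a sequence is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Start with the model of rank $0$, and suppose that a complete model of rank $j$ has been constructed. Choose $r>0$ such that $\pi_\infty$ is injective on the closed $r$-ball, and put $P=\{\pi(\lambda):|\lambda|\le r\}$. Then $W$ consists exactly of the sequences in $P$ tending to $e$. Let $\ep>0$ be the least escape norm of an element outside $P$, with $\ep=1$ if there is none. We claim that if $\ep\to0$, then there is a complete model of larger rank.

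The minimizing sequence is not in $W$, so completeness gives $\ep_a=o(\ep)$ for all $a\le j$. By \eqref{eq:linear}, $L_\ep$ maps $W\cap\Gamma[\ep]$ onto $E=\iota(\R^j)$. Also, any $\gamma\in\Gamma[\ep]$ with $|L_\ep\gamma|<1$ has $\|\gamma\|<\ep$, so it lies in $W$. Hence any $\gamma\in\Gamma[\ep]$ with $\mathrm{dist}(L_\ep\gamma,E)<1$ lies in $W$. It follows that $L_\ep$ identifies $\Gamma[\ep]/(W\cap\Gamma[\ep])$ with a non-trivial discrete subgroup of $\g/E$. Choose $u_{j+1},\dots,u_{j'}\in\Gamma[\ep]$ representing a basis of it, and put $\ep_b=\ep$ for $j<b\le j'$.

We adjoin these elements one at a time. Suppose that the model has been extended to rank $b-1$. For $a<b$ the commutator of $u_b$ and $u_a$ has norm $O(\ep\ep_a)=o(\ep)$, so it lies in $W$. Thus
\[
u_bu_au_b^{-1}=\pi(\lambda_a*x_a),\qquad \lambda_a=O(\ep\ep_a).
\]
The exponents $n_c$ of $\lambda_a$ are integers with $n_c\ep_c=o(\ep_a)$, so they vanish for $c\ge a$. By Lemma~\ref{lem:subst}, $x_a\mapsto\lambda_a*x_a$ defines an endomorphism $\alpha$ of $\Delta$. It is unitriangular, hence an automorphism, and its linear extension satisfies $\alpha-\mathrm{id}=O(\ep)$. Therefore $\ep^{-1}\log\alpha$ is a bounded, strictly triangular derivation. Extend the bracket by
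\[
[e_b,x]=\ep^{-1}(\log\alpha)x .
\]
Conjugation by $x_b=\ep e_b$ is now $\alpha$. So $\Delta\rtimes\langle x_b\rangle$, with $\pi(x_b)=u_b$, is a model of rank $b$. The model of rank $j'$ is complete, because $\Gamma[\ep]$ is generated by $W\cap\Gamma[\ep]$ and the new elements. This proves the claim.

The rank is at most $\dim G$, so we reach a model for which $\lim\ep>0$. For this model $W$ contains every sequence tending to $e$, and by \eqref{eq:norm} the image of $\pi_\infty$ contains a neighborhood of $e$. Thus $\iota$ is an isomorphism of Lie algebras. Use it to identify $\R^j$ with $\g$. Then $\pi_\infty=\exp$, which proves (1).

For (2), take any $\lambda'\in\Delta$ tending to $x$, and note that $\pi(\lambda')^{-1}\gamma\in W$. Uniqueness follows from the injectivity of $\pi$ on sequences tending to $0$. For (3), Lemma~\ref{lem:subst} gives an endomorphism $\alpha$, and $\alpha(e_a)=x_a'/\ep_a\to\Ad g\,(e_a)$ by \eqref{eq:linear} and Lemma~\ref{lem:velocity}. By the uniqueness in (2), the endomorphism obtained from $\gamma^{-1}$ is inverse to $\alpha$.
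\end{proof}

\section{Deformation of the limit group}

In this section we construct $V$, the groups $G^t$ and the homomorphisms $\theta_i$.

\subsection{The parameter space}
By Theorem~\ref{thm:local}, $\g$ is nilpotent. The kernel $K$ of the covering homomorphism $\exp\colon(\g,*)\to G_0$ is a discrete additive subgroup of the center of $\g$. Let $\z_0$ be its linear span.

By Theorem~\ref{thm:local}(2), each vector in a basis of $K$ is the limit of a sequence $\kappa_i\in\ker\pi_i$. The uniqueness statement shows that conjugation by $\kappa_i$ fixes the generators of $\Delta_i$, so $\kappa_i$ is central in $N_i$. After a linear change of coordinates tending to the identity, we may assume that these sequences are constant. Then $K\subset\ker\pi_i$, the group $K$ is central in $N_i$, and by uniqueness again,
\begin{equation}\label{eq:kernel}
\text{every bounded sequence in $\ker\pi_i$ is constant, with value in $K$.}
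\end{equation}

Write $Q=F/\mathcal R$, where $F$ is free on finitely many letters $s_a$ and $\mathcal R$ is the normal closure of finitely many words $r_b$. Choose a homomorphism $\sigma\colon F\to G$ lifting $F\to Q$, and homomorphisms $\sigma_i\colon F\to\Gamma_i$ with $\sigma_i(s_a)\to\sigma(s_a)$. Theorem~\ref{thm:local} provides:
\begin{itemize}
\item automorphisms $\alpha_{a,i}\to\Ad\sigma(s_a)$ lifting conjugation by $\sigma_i(s_a)$;
\item convergent sequences $\xi_{b,i}\in\Delta_i$ with $\pi_i(\xi_{b,i})=\sigma_i(r_b)$.
\end{itemize}
By \eqref{eq:kernel}, $\alpha_{a,i}$ agrees with $\Ad\sigma(s_a)$ on $K$, and so on $\z_0$. The upper central series of $\g/\z_0$, for the $i$-th bracket, gives a flag
\[
0=\z_{-1}\subset\z_0\subset\z_1\subset\dots\subset\z_l=\g
\]
which is preserved by each $\alpha_{a,i}$. These flags converge. After a second linear change of coordinates, tending to the identity and fixing $\z_0$ pointwise, we may assume that the flag does not depend on $i$.

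Consider the finite-dimensional vector space of tuples $t=(\beta,\alpha_a,\alpha_a',\xi_b)$, where $\beta\colon\g\times\g\to\g$ is bilinear, $\alpha_a$ and $\alpha_a'$ are linear maps of $\g$, and $\xi_b\in\g$. Let $t_i$ be the tuple formed by the $i$-th bracket and by $\alpha_{a,i}$, $\alpha_{a,i}^{-1}$, $\xi_{b,i}$. Put $t_\infty=\lim t_i$.

\begin{lemma}\label{lem:noether}
There is a compact semialgebraic set $V$ which contains $t_i$ for almost all $i$, strongly deformation retracts to $t_\infty$, and has the following property: every polynomial that vanishes at $t_i$ for almost all $i$ vanishes on $V$.
\end{lemma}

\begin{proof}
The real algebraic sets containing $t_i$ for almost all $i$ are closed under finite intersections. By Hilbert's basis theorem there is a smallest one. It has the stated vanishing property, and it contains $t_\infty$ because it is closed. Let $V$ be its intersection with a small closed ball centered at $t_\infty$. This is a cone with vertex $t_\infty$ by the local conic structure theorem \cite[Section~9.3]{BCR}.
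\end{proof}

The point of the lemma is that the set of indices on which a polynomial is known to vanish depends on the polynomial, while the set $\{i:t_i\in V\}$ does not.

\subsection{The groups $G^t$}
The following conditions are polynomial in $t$:
\begin{enumerate}[(a)]
\item $\beta$ is a Lie bracket with $\beta(\g,\z_j)\subset\z_{j-1}$ for all $j\ge0$;
\item $\alpha_a$ is an automorphism of $\beta$ with inverse $\alpha_a'$, preserves the flag, and equals $\Ad\sigma(s_a)$ on $\z_0$;
\item the word $r_b$, evaluated on the $\alpha_a$, is conjugation by $\xi_b$.
\end{enumerate}
They hold at $t_i$. For (c), both automorphisms are bounded and lift conjugation by $\sigma_i(r_b)$, so they agree on the generators of $\Delta_i$. Hence (a)--(c) hold on all of $V$.

Each $t\in V$ thus determines a nilpotent group $N^t=(\g,*_t)$ and an action $\alpha_t$ of $F$ on it. In $N^t\rtimes F$, the elements
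\[
w\,(\xi_b^{-1}r_b)\,w^{-1},\qquad w\in F,
\]
centralize $N^t$ by (c). So they generate a normal subgroup $P^t$. The subgroup $K$ is normal as well, by (a) and (b). For $t=t_i$ the group $KP^{t_i}$ is contained in $\Delta_i\rtimes F$, and it is killed by the homomorphism
\[
\Pi_i\colon\Delta_i\rtimes F\to\Gamma_i,\qquad \Pi_i(\lambda w)=\pi_i(\lambda)\sigma_i(w).
\]

A formal word $\nu$ in the above generators evaluates to an element $y_\nu(t)\,r_\nu\in P^t$. Here $y_\nu$ is a polynomial map into $\g$, and $r_\nu\in\mathcal R$ is independent of $t$. Every element of $\mathcal R$ is of the form $r_\nu$.

\begin{lemma}\label{lem:key}
For every $t\in V$, we have $P^t\cap N^t\subset K$.
\end{lemma}

\begin{proof}
Fix a word $\nu$ with $r_\nu=1$. Then $y_\nu(t_i)$ lies in $\ker\pi_i$ and converges to $y_\nu(t_\infty)$. By \eqref{eq:kernel}, there is $\kappa\in K$ with $y_\nu(t_i)=\kappa$ for almost all $i$. By Lemma~\ref{lem:noether}, $y_\nu\equiv\kappa$ on $V$.
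\end{proof}

Define
\[
G^t=(N^t\rtimes F)/KP^t .
\]
By Lemma~\ref{lem:key}, this is an extension $1\to N^t/K\to G^t\to Q\to1$. Choose representatives $\hat q\in F$ of the elements $q\in Q$, with $\hat1=1$. Every element of $G^t$ is uniquely of the form $x\hat q$, with $x\in\g/K$. We identify it with the point $\exp(x)\sigma(\hat q)$ of $G$. Writing $\hat q\hat q'=r_\nu\widehat{qq'}$, we obtain
\begin{equation}\label{eq:law}
(x\hat q)(x'\hat q')=\big(x*_t\alpha_t(\hat q)x'*_t(-y_\nu(t))\big)\,\widehat{qq'} .
\end{equation}
There is a similar formula for inverses. So $G^t$ is a Lie group structure on $G$ which depends continuously on $t$, and $G^{t_\infty}=G$.

Put $T=\exp\z_0$, a torus, and $Z_j=\exp\z_j$. The following facts are immediate from (a)--(c).
\begin{enumerate}[(F1)]
\item Every $G^t$ has the same components as $G$, and the same group of components $Q$.
\item For $\tau\in T$ and $g\in G$, the products $\tau g$ and $g\tau$ do not depend on $t$. The torus $T$ is central in the identity component.
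\item Each $Z_j$ is normal in $G^t$. For $j\ge1$, the quotient $Z_j/Z_{j-1}$ is the vector group $\z_j/\z_{j-1}$. For all $j\ge0$, conjugation induces a linear representation of $Q$ on $\z_j/\z_{j-1}$, depending continuously on $t$.
\end{enumerate}

\subsection{The lattices}
Let
\[
\Lambda_i=(\Delta_i\rtimes F)/KP^{t_i}=\{\lambda\hat q:\lambda\in\Delta_i/K,\ q\in Q\}.
\]
This is a discrete cocompact subgroup of $G^{t_i}$, and $\Pi_i$ descends to $\bar\Pi_i\colon\Lambda_i\to\Gamma_i$.

\begin{lemma}\label{lem:lattice}
The map $\bar\Pi_i$ is an isomorphism. Its inverse $\theta_i$ satisfies $\gamma_i\to g$ if and only if $\theta_i(\gamma_i)\to g$.
\end{lemma}

\begin{proof}
Call a sequence in $\Lambda_i$ bounded if it stays in a compact subset of $G$. By \eqref{eq:law}, products of bounded sequences are bounded. By Theorem~\ref{thm:local}(1), a bounded sequence has the same limit as its image under $\bar\Pi_i$. Conversely, if $\gamma_i\to\exp(x)\sigma(\hat q)$, we can apply Theorem~\ref{thm:local}(2) to $\gamma_i\sigma_i(\hat q)^{-1}$. Together with \eqref{eq:kernel}, this shows that every bounded sequence in $\Gamma_i$ has exactly one bounded lift to $\Lambda_i$.

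In particular, every $\gamma\in\Sigma_i$ has a lift $\theta_i(\gamma)$ in a fixed compact neighborhood of $G(20D)$. If $a_i,b_i,a_ib_i\in\Sigma_i$, then $\theta_i(a_i)\theta_i(b_i)$ and $\theta_i(a_ib_i)$ are bounded lifts of the same sequence, so they agree. By Lemma~\ref{lem:present}(2), $\theta_i$ extends to a homomorphism $\Gamma_i\to\Lambda_i$, and $\bar\Pi_i\theta_i=\mathrm{id}$.

By Lemma~\ref{lem:present}(1), $\theta_i$ takes bounded sequences to bounded sequences. So $\theta_i\bar\Pi_i$ fixes every bounded sequence in $\Lambda_i$. But $\Lambda_i$ is generated by a fixed finite number of bounded sequences, namely the generators of $\Delta_i$ and the letters $s_a$. Hence $\theta_i\bar\Pi_i=\mathrm{id}$. The last assertion follows from the first paragraph.
\end{proof}

\section{Deformation of the action}

We now construct the actions of $G^t$ on $X$. Only (F1)--(F3) and the topology of $V$ will be used.

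The group $G_0/T$ is simply connected and nilpotent, so it has no non-trivial compact subgroup. Its proper action on $X/T$ is therefore free. By the slice theorem \cite{Pal}, $X/T\to Y=X/G_0$ is a principal bundle. It is trivial, since the group is contractible and the base is metrizable. Thus there is a continuous $G_0$-equivariant map $X\to G_0/T$. Let $S\subset X$ be the preimage of the identity.

The set $S$ is $T$-invariant and $S/T=Y$. For $g\in G_0$ and $s\in S$, we have $gs\in S$ exactly when $g\in T$. A linear complement to $\z_0$ gives a continuous section of $G_0\to G_0/T$. So we can write
\[
x=n(x)s(x),\qquad n(x)\in G_0,\quad s(x)\in S,
\]
with $n$ and $s$ continuous on $X$. Put
\[
\mathcal G=\{(g,s)\in G\times S:gs\in S\}.
\]
Given $q\in Q$ and $s\in S$, the elements $g$ of the component $q$ with $(g,s)\in\mathcal G$ form a single coset $Tg(q,s)$. We may take $g(q,s)=n(\sigma(\hat q)s)^{-1}\sigma(\hat q)$, which is continuous in $s$.

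Below, $\cdot_t$ denotes the product of $G^t$, and inverses in such products are taken in $G^t$. Juxtaposition refers to $G$ and its given action.

\begin{lemma}\label{lem:cocycle}
There is a continuous map $V\times\mathcal G\to G$, written $c_t(g,s)$, such that:
\begin{enumerate}
\item $c_{t_\infty}(g,s)=g$, and $c_t(g,s)$ lies in the component of $g$;
\item $c_t(\tau g,\tau's)=\tau c_t(g,s)$ for $\tau,\tau'\in T$;
\item $c_t(gh,s)=c_t(g,hs)\cdot_tc_t(h,s)$ whenever $s,hs,ghs\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $c_t(g,s)=g$ satisfies (1) and (2). For any continuous map with these two properties, consider the defect
\[
\Omega_t=c_t(g,hs)\cdot_tc_t(h,s)\cdot_tc_t(gh,s)^{-1}\in G_0=Z_l .
\]
By (2) and (F2), it is unchanged if we multiply $g$, $h$ or $s$ on the left by an element of $T$. So it is a continuous function $\Omega_t(q,q',y)$ on $V\times Q\times Q\times Y$, where $q$, $q'$, $y$ are the classes of $g$, $h$, $s$. It equals $e$ for $t=t_\infty$. Suppose that $\Omega$ takes values in $Z_j$. We modify $c$ so that $\Omega$ takes values in $Z_{j-1}$. Since $Z_{-1}=\{e\}$, this will prove the lemma.

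If $j\ge1$, let $\omega_t$ be the class of $\Omega_t$ in $\z_j/\z_{j-1}$. Expanding a triple product in two ways gives
\begin{equation}\label{eq:cocycle}
\omega_t(q,q',q''y)+\omega_t(qq',q'',y)=q\,\omega_t(q',q'',y)+\omega_t(q,q'q'',y),
\end{equation}
where $Q$ acts as in (F3). If $j=0$, then $\Omega$ takes values in $T=\z_0/K$. Since $V$ strongly deformation retracts to $t_\infty$, the map $\Omega$ has a continuous lift $\omega$ to $\z_0$ with $\omega_{t_\infty}=0$. The two sides of \eqref{eq:cocycle} then differ by a continuous $K$-valued function that vanishes at $t_\infty$. As $V$ is connected, \eqref{eq:cocycle} holds in this case too.

The discrete group $Q$ acts properly and cocompactly on $Y$. Choose a compactly supported continuous function $\chi$ on $Y$ with $\sum_{k\in Q}\chi(k^{-1}y)=1$, and put
\[
b_t(q,y)=\sum_{k\in Q}\chi(k^{-1}y)\,\omega_t(q,k,k^{-1}y).
\]
The sum is locally finite, and $b_{t_\infty}=0$. In \eqref{eq:cocycle}, replace $(q'',y)$ by $(k,k^{-1}y)$, multiply by $\chi(k^{-1}y)$ and sum over $k$. This gives
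\[
\omega_t(q,q',y)=b_t(q,q'y)+q\,b_t(q',y)-b_t(qq',y).
\]
Lift $b_t$ to a map $\tilde b_t$ into $\z_j$ by a fixed linear section, and replace $c_t(g,s)$ by $\exp(-\tilde b_t(q,y))\cdot_tc_t(g,s)$. Properties (1) and (2) persist. By the last identity, the new defect lies in $Z_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deform}]
By Lemma~\ref{lem:cocycle}(3), the rule
\[
(k,s)\sim(k\cdot_tc_t(g,s)^{-1},\,gs),\qquad(g,s)\in\mathcal G,
\]
is an equivalence relation on $G^t\times S$. Taking $g=g(q,s)$, where $q$ is the component of $k$, shows that each class meets $G_0\times S$. Parts (2) and (3) of the lemma give $c_t(\tau,s)=\tau$ for $\tau\in T$. So two pairs $(n,s)$ and $(n',s')$ in $G_0\times S$ are equivalent exactly when $(n',s')=(n\tau^{-1},\tau s)$ for some $\tau\in T$, that is, when $ns=n's'$. Therefore the classes are the fibers of the surjection
\[
\Phi_t\colon G^t\times S\to X,\qquad
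\Phi_t(k,s)=\big(k\cdot_tc_t(g(q,s),s)^{-1}\big)\,g(q,s)\,s .
\]
Left multiplication in $G^t$ preserves the relation. It thus descends to an action on $X$, given by
\[
k\circ_tx=\Phi_t\big(k\cdot_tn(x),\,s(x)\big).
\]
This is continuous in $(t,k,x)$, and it is the given action for $t=t_\infty$. The orbits of the identity component are the $G_0$-orbits, and the induced action of $Q$ on $Y$ does not depend on $t$. Hence $G^t$ and $G$ have the same orbits.

We next show that the actions are proper, uniformly in $t$:
\begin{equation}\label{eq:proper}
\{k\in G:(k\circ_tC)\cap C\ne\emptyset\text{ for some }t\in V\}\ \text{ is precompact}
\end{equation}
for every compact $C\subset X$. Let $x$ and $k\circ_tx$ lie in $C$. Since $Q$ acts properly on $Y$, the component $q$ of $k$ ranges over a finite set. So $n(x)$, $s=s(x)$, $g=g(q,s)$ and $c_t(g,s)$ range over compact sets. The element $k\cdot_tn(x)\cdot_tc_t(g,s)^{-1}\in G_0$ carries $gs$ into $C$ under the given action, so it also ranges over a compact set. As $V$ is compact, so does $k$.

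Now return to the original groups $\Gamma_i$, and compose the maps of Lemma~\ref{lem:lattice} with $\Gamma_i\to\Gamma_i/H_i$. This proves the theorem along the ultrafilter. To extract a subsequence, let $\phi_i$ be the maps on groups which realize the equivariant convergence, and fix a metric on $G$. For each integer $R$ and almost all $i$, the maps $\theta_i$ and $\phi_i$ are $1/R$-close on $\Gamma_i(R)$, we have $\theta_i^{-1}(G(R))\subset\Gamma_i(R+1)$, and $|t_i-t_\infty|<1/R$. A diagonal subsequence has all the required properties.
\end{proof}

\section{From local to global homeomorphisms}

Recall that $\rho_i(\gamma)x=\theta_i(\gamma)\circ_{t_i}x$. By Theorem~\ref{thm:deform} and \eqref{eq:proper}:
\begin{enumerate}[(A)]
\item if $\gamma_i\to g$ and $x_i\to x$ in $X$, then $\rho_i(\gamma_i)x_i\to gx$;
\item if $x_i$ and $\rho_i(\gamma_i)x_i$ are bounded in $X$, then $\gamma_i$ is bounded.
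\end{enumerate}
These two facts let us compare points of $X_i$ and $X$ arbitrarily far from the base points.

\begin{definition}
Sequences $z_i\in X_i$ and $x_i\in X$ are \emph{matched}, written $z_i\approx x_i$, if there are $\delta_i\in\Gamma_i$ such that $\delta_iz_i$ and $\rho_i(\delta_i)x_i$ converge to the same point of $X$. A sequence of open embeddings $f_i\colon O_i\to X$, with $O_i\subset X_i$ open, is \emph{good} if $z_i\approx f_i(z_i)$ for every sequence $z_i\in O_i$.
\end{definition}

\begin{lemma}\label{lem:match}
Suppose that $z_i\approx x_i$, and let $\gamma_i\in\Gamma_i$ be any sequence.
\begin{enumerate}
\item $\gamma_iz_i\approx\rho_i(\gamma_i)x_i$.
\item If one of these two sequences is bounded, both converge to the same point.
\item If also $z_i'\approx x_i$, then $d(z_i,z_i')\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta_i$ be as in the definition. For (1), use $\delta_i\gamma_i^{-1}$. In (2), the sequence $\gamma_i\delta_i^{-1}$ is bounded, either because it acts isometrically on $X_i$ or by (B). So it converges, and (A) applies. For (3), apply (2) to $z_i'\approx x_i$ with $\gamma_i=\delta_i$. Then $\delta_iz_i'$ and $\delta_iz_i$ have the same limit.
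\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Choose a maximal $1$-separated net in $X_i$. By cocompactness and convergence, the number of net points in a ball of radius $20$ is bounded independently of $i$. So the net can be colored with a fixed number $m$ of colors in such a way that points of the same color are at least $20$ apart. Let $W_j(r)\subset X_i$ be the union of the open $r$-balls around the net points of colors $1,\dots,j$. Then $W_0(r)=\emptyset$, and $W_m(r)=X_i$ for $r>1$.

\smallskip
\emph{Claim. Let $1<r'<r\le2$. If there is a good sequence $f_i$ on $W_{j-1}(r)$, then there is one on $W_j(r')$.}
\smallskip

Put $r''=(r+r')/2$ and $\delta=(r-r'')/5$. For each net point $a$ of color $j$, choose $\gamma_a\in\Gamma_i$ with $d(\gamma_aa,p_i)\le D$, and put
\[
k_a=h_i\circ\gamma_a\colon B_5(a)\to X,\qquad C_a=W_{j-1}(r'')\cap B_{r''}(a).
\]
The open embedding $k_a$ changes distances by $o(1)$, uniformly in $a$. Its image contains the connected set $B_4(k_a(a))$, since it meets this ball in a relatively open and closed set.

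Fix a finite set $\mathcal N\subset X$ whose open $\delta$-neighborhood contains $B_{D+3}(p)$. For $l=1,2,3$, let $U_a^l$ be the open $l\delta$-neighborhood of $\{y\in\mathcal N:d(y,k_a(C_a))<\delta\}$. As $a$ and $i$ vary, only finitely many triples $(U_a^1,U_a^2,U_a^3)$ occur. By the choice of $\delta$,
\[
k_a(C_a)\subset U_a^1,\qquad \overline{U_a^3}\subset k_a\big(W_{j-1}(r)\cap B_r(a)\big).
\]
Consider the open embeddings
\[
\varphi_a=\rho_i(\gamma_a)\circ f_i\circ k_a^{-1}\colon U_a^3\to X .
\]
Since $f_i$ is good, Lemma~\ref{lem:match}(2) shows that they are $o(1)$-close to the inclusion, uniformly in $a$. Apply Theorem~\ref{thm:sieb} to each of the finitely many triples. We obtain open embeddings $\psi_a\colon U_a^3\to X$, again uniformly $o(1)$-close to the inclusion, with $\psi_a=\mathrm{id}$ on $U_a^1$ and $\psi_a=\varphi_a$ outside $U_a^2$. Define
\[
f_i'=\begin{cases}
\rho_i(\gamma_a)^{-1}k_a&\text{on }B_{r''}(a),\\
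\rho_i(\gamma_a)^{-1}\psi_ak_a&\text{on }W_{j-1}(r'')\cap k_a^{-1}(U_a^3),\\
f_i&\text{on }W_{j-1}(r'')\setminus\bigcup_ak_a^{-1}\big(\overline{U_a^2}\big).
\end{cases}
\]
These open sets cover $W_j(r'')$, and sets belonging to different points $a$ are disjoint. For the same $a$, the first two formulas overlap on $C_a$, where they agree because $\psi_a=\mathrm{id}$ on $U_a^1$. The last two agree because $\psi_a=\varphi_a$ outside $U_a^2$. The first and last do not overlap. Each formula is an open embedding, and $z_i\approx f_i'(z_i)$ for every sequence $z_i\in W_j(r'')$.

It remains to check injectivity on $W_j(r')$. If $f_i'(z_i)=f_i'(z_i')$ there, then $d(z_i,z_i')\to0$ by Lemma~\ref{lem:match}(3). If $z_i\in B_{r'}(a)$ for some $a$ of color $j$, both points lie in $B_{r''}(a)$. Otherwise both lie in $W_{j-1}(r'')$. In that case, if one lies in some $k_a^{-1}(\overline{U_a^2})$, then both lie in $k_a^{-1}(U_a^3)$. So a single formula always applies to both points, and $z_i=z_i'$. This proves the claim.

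After $m$ steps we obtain a good sequence of open embeddings $f_i\colon X_i\to X$. By Lemma~\ref{lem:match}(2), for almost all $i$ and all $z\in X_i$, $\gamma\in\Gamma_i$,
\[
d(\gamma z,p_i)\le D\quad\Longrightarrow\quad\rho_i(\gamma)f_i(z)\in B_{D+1}(p).
\]
Fix such an $i$ and a compact set $C\subset X$. Since $\rho_i$ is proper, only finitely many $\gamma$ carry a point of $C$ into $B_{D+1}(p)$. So $f_i^{-1}(C)$ is bounded, and $f_i$ is proper. Its image is then open and closed in the connected space $X$. Hence $f_i$ is a homeomorphism.

If $z_i\to x$, then $f_i(z_i)\to x$ by Lemma~\ref{lem:match}(2). Finally, for arbitrary sequences $\gamma_i$ and $z_i$, both $\gamma_iz_i$ and $f_i^{-1}\rho_i(\gamma_i)f_i(z_i)$ are matched with $\rho_i(\gamma_i)f_i(z_i)$. Their distance tends to $0$ by Lemma~\ref{lem:match}(3), which gives the uniform estimate. Pass to a diagonal subsequence as before.
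\end{proof}

\begin{proof}[Proof of the Main Theorem]
If the theorem fails, then there are $\ep>0$ and a subsequence along which no homeomorphism $X_i\to X$ is a pointed $\ep$-approximation. Realize the convergence by the open embeddings of Theorem~\ref{thm:pointed}. After passing to a further subsequence, $\Gamma_i$ converges to a closed subgroup $G\subset\Iso(X)$ \cite{FY92}, and $G$ is a Lie group \cite{FY94}. Theorem~\ref{thm:glue} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:finite} and~\ref{cor:aspherical}]
Suppose that manifolds $M_i$ as in Corollary~\ref{cor:finite} have pairwise non-homeomorphic universal covers. A subsequence of $(\widetilde M_i,\tilde p_i)$ converges to an Alexandrov space, which is $n$-dimensional by the volume bound \cite{BGP}. This contradicts the Main Theorem.

By Guth's theorem \cite{Guth}, the universal cover of any closed aspherical Riemannian $n$-manifold contains a unit ball of volume at least $c(n)>0$. So Corollary~\ref{cor:aspherical} follows from Corollary~\ref{cor:finite}.
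\end{proof}

\section{The homotopy type of the quotients}

\begin{proof}[Proof of Theorem~\ref{thm:quotient}]
Let $X_i=\widetilde M_i$ and $\Gamma_i=\pi_1(M_i)$, and pass to the subsequence given by Theorem~\ref{thm:glue}. Besides the deck action, $\Gamma_i$ has a second proper action on $X_i$,
\[
\gamma\star z=f_i^{-1}\rho_i(\gamma)f_i(z).
\]
It satisfies $d(\gamma\star z,\gamma z)<\ep_i$ for all $\gamma$ and $z$, where $\ep_i\to0$.

The space $X$ is a manifold, hence locally contractible. Using the embeddings $h_i$ and cocompactness, we obtain the following. For every $\eta>0$ there is $\delta>0$ such that, for large $i$, each $\delta$-ball in $X_i$ is contractible in the concentric $\eta$-ball. For large $i$, this allows a fixed number of successive extensions of maps over cells, with all images of cells remaining small.

We first show that the action $\star$ is free. Its stabilizers are finite. If one is non-trivial, some subgroup $\Z_\ell\subset\Gamma_i$ of prime order fixes a point $z$. The deck orbit $\Z_\ell z$ then lies in $B_{\ep_i}(z)$. Let $E$ be a contractible free $\Z_\ell$-CW complex. We construct a map from its skeleton $E^{(n+1)}$ to $X_i$, equivariant for the deck action. Send the vertices to $\Z_\ell z$. Inductively, extend over one cell in each orbit inside a small ball $B_\eta(z)$, and then by equivariance; the translates stay in $B_{\eta+\ep_i}(z)$. The deck action is free, so we obtain maps
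\[
E^{(n+1)}/\Z_\ell\longrightarrow X_i/\Z_\ell\longrightarrow E/\Z_\ell,
\]
where the second one classifies the covering. Their composition is homotopic to the inclusion, so it is surjective onto $H_{n+1}(E/\Z_\ell;\Z_\ell)\ne0$. This is impossible, since $X_i/\Z_\ell$ is an $n$-manifold. Hence $\rho_i$ is free, $\theta_i$ is injective, and $X/\theta_i(\Gamma_i)$ is a closed topological manifold.

Next, triangulate $M_i$ so that the lifted simplices in $X_i$ have diameter less than $\ep_i$. We construct a map $\Psi\colon X_i\to X_i$ with $\Psi(\gamma z)=\gamma\star\Psi(z)$. Let $\Psi$ fix one vertex in each deck orbit. Extend it skeleton by skeleton, over one simplex in each orbit inside a small ball, and then by equivariance. Since
\[
d(\Psi(\gamma z),\gamma z)\le\ep_i+d(\Psi(z),z),
\]
the map stays uniformly close to the identity at each stage. The same extension procedure on $X_i\times[0,1]$, without equivariance, shows that $\Psi$ is homotopic to the identity.

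Thus $f_i\circ\Psi\colon X_i\to X$ is a homotopy equivalence of simply connected spaces which intertwines the deck action with $\rho_i$. The induced map $M_i\to X/\theta_i(\Gamma_i)$ is an isomorphism on all homotopy groups. By Whitehead's theorem it is a homotopy equivalence.
\end{proof}

\end{document}
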